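\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\cf}{cf}

\begin{document}
\begin{center}
{\LARGE\bf Compactly generated simple envelopes\\[4pt] of free pro-$p$ groups}
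\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
A basic problem about simple locally compact groups is to decide which profinite groups can be open in them. We prove that every non-abelian free pro-$p$ group of finite rank is an open subgroup of a compactly generated simple group, and we determine exactly which free pro-$\C$ groups of finite rank have this property. The main step shows that the $p$-commensurator of a free group is finitely generated. We also treat pro-$p$ surface groups, and we find all normal subgroups of the abstract commensurators of free groups and closed orientable surface groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Every totally disconnected locally compact group has a profinite open subgroup. If the group is also compactly generated, non-discrete and simple, then this subgroup is subject to strong restrictions. It cannot be solvable \cite{Willis}, and its composition factors fall into finitely many isomorphism types \cite{CRW17}. Barnea, Ershov and Weigel began a systematic study of which profinite groups occur, using the commensurator of the profinite group as their main tool \cite{BEW}. The familiar examples come from algebraic groups over local fields, Kac--Moody groups, and groups of automorphisms or almost automorphisms of trees.

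Free pro-$p$ groups are a natural test case, because their commensurators are very large. They were investigated by Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW}. These authors showed that the $p$-commensurator of a free group has a simple subgroup of index at most two, and used it to build a simple group with an open free pro-$p$ subgroup. They also built compactly generated simple groups whose compact open subgroups are quotients of free pro-$p$ groups. Their work leaves open whether the free pro-$p$ group itself can be open in a compactly generated simple group. We show that it can.

The idea is to picture a $(\Z/p\times\Z/p)$-cover of a graph as a grid. An automorphism lifted from one intermediate cover can perform a chosen move at every vertex of one row, and an automorphism lifted from another can do so along one column. Their commutator acts only where the row meets the column. This recovers automorphisms of the top cover from those of the intermediate ones, and by induction the first two levels of the tower of covers generate all the others. To state our results we use the following terminology.

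\begin{defn}(Envelopes and full classes)\\
An \emph{envelope} of a profinite group is a topological group that contains it as an open subgroup \cite{BEW}. A class $\C$ of finite groups is \emph{full} if it contains a non-trivial group and is closed under subgroups, quotients and extensions. It has \emph{finite type} if it contains only finitely many simple groups up to isomorphism.
\end{defn}

\begin{thm}\label{thm:prop}
For every prime $p$, every non-abelian free pro-$p$ group of finite rank has a compactly generated, abstractly simple envelope.
\end{thm}

This is a special case of the next theorem, proved in Section \ref{sec:envelopes}. It says that for free pro-$\C$ groups the known restriction on composition factors is the only one.

\begin{thm}(Simple envelopes)\label{thm:envelope}\\
Let $\C$ be a full class and let $\wh F$ be a free pro-$\C$ group of finite rank at least $2$. The following are equivalent:
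\begin{enumerate}
\item $\C$ has finite type.
\item $\wh F$ has a compactly generated, abstractly simple envelope.
\item $\wh F$ has a compactly generated, topologically simple envelope.
\end{enumerate}
\end{thm}

The envelope is a completion of a countable group. Let $F$ be a non-abelian free group of finite rank, and let $\Comm_\C(F)$ be the group of germs of isomorphisms between subgroups that are open in the pro-$\C$ topology. Inside it lies the group $T_\C(F)$ generated by the special automorphism groups $\SAut(K)$ of all open subgroups $K$ of rank at least $3$ (see Section \ref{sec:prelim}). The following theorem, proved in Section \ref{sec:discrete}, is the core of the paper.

\begin{thm}(Finite generation)\label{thm:fg}\\
If $\C$ is a full class of finite type, then $T_\C(F)$ is a finitely generated simple group. If $\C$ is the class of $p$-groups and $F$ has rank at least $7$, then $T_\C(F)$ is generated by $\SAut(F)$ and $\SAut(H)$, for any one normal subgroup $H\triangleleft F$ of index $p$.
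\end{thm}

For $p$-groups the simplicity of $T_\C(F)$ is due to \cite{BELRVW}, where finitely generated simple subgroups of the commensurator are also constructed. What is new is that finitely many elements generate the whole of $T_\C(F)$. By contrast, the abstract commensurator of $F$ is not finitely generated \cite{BB}. We record a consequence that involves only pro-$p$ groups.

\begin{cor}\label{cor:char}
A free pro-$p$ group of finite rank at least $7$ and an open subgroup of index $p$ have no non-trivial closed characteristic subgroup in common.
\end{cor}

Lubotzky asked whether the abstract commensurator $\Comm(F)$ is simple. It is shown in \cite{BELRVW} that it is not even virtually simple, the obstruction coming from composition factors of finite quotients. In Section \ref{sec:normal} we show that this obstruction accounts for all proper quotients. Write $Z(\C)$ for the free abelian group on the isomorphism classes of non-abelian simple groups in $\C$.

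\begin{thm}(Normal subgroups)\label{thm:normal}\\
Let $\C$ be a full class. Then $T_\C(F)$ is simple and lies in every non-trivial normal subgroup of $\Comm_\C(F)$. There is an epimorphism $\delta:\Comm_\C(F)\to Z(\C)$ whose kernel contains $T_\C(F)$ with index at most $2$, and the index is $1$ if $\Z/2\in\C$.
\end{thm}

In particular, the commutator subgroup of $\Comm(F)$ is simple, and the abelianisation is free abelian of infinite rank. Together with Theorem \ref{thm:fg}, the theorem also shows that $\Comm_\C(F)$ is finitely generated when $\C$ has finite type.

The grid argument works with Dehn twists too, and in Section \ref{sec:surfaces} we prove the following. The group $\Comm(\Gamma)$ in part (2) is the baseleaf-preserving mapping class group of the universal hyperbolic solenoid \cite{Odden}.

\begin{thm}(Surface groups)\label{thm:surface}\\
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least $2$.
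\begin{enumerate}
\item For every prime $p$, the pro-$p$ completion of $\Gamma$ has a compactly generated, abstractly simple envelope.
\item The subgroup $T<\Comm(\Gamma)$ generated by the Dehn twists of all finite covers is simple, and lies in every non-trivial normal subgroup. Moreover $\Comm(\Gamma)/T\cong\Z/2\times Z(\C)$, where $\C$ is the class of all finite groups.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{RZ10} for background on profinite groups.

\begin{nota}
Throughout, $\C$ is a full class and $F$ is a non-abelian free group of finite rank. In this section $\Gamma$ is either $F$ or a closed orientable surface group of genus at least $2$. Its pro-$\C$ completion is $\wh\Gamma$. Maps are composed from right to left, and we write
$$[A,B]:=A^{-1}BAB^{-1}.$$
\end{nota}

\subsection{Commensurators}

\begin{defn}(Open subgroups)\\
A subgroup $K<\Gamma$ is \emph{open}, or \emph{$\C$-open}, if it contains a normal subgroup of $\Gamma$ with quotient in $\C$.
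\end{defn}

Since $\C$ is full, the topology induced on an open subgroup $K$ is its own pro-$\C$ topology, and its closure in $\wh\Gamma$ is $\wh K$. The open characteristic subgroups of $K$ form a base at the identity. Also $\C$ contains all $p$-groups for some $p$, so $\Gamma$ embeds in $\wh\Gamma$.

\begin{remk}\label{remk:subclass}
Any finitely many $\C$-open subgroups are $\C_0$-open for some full class $\C_0\subset\C$ of finite type. Indeed they contain a common proper open normal subgroup $M$, and we can take $\C_0$ to consist of the groups whose composition factors are sections of $\Gamma/M$.
\end{remk}

\begin{defn}(Commensurators)\\
The group $\Comm_\C(\Gamma)$ consists of the isomorphisms between open subgroups of $\Gamma$, where two are identified if they agree on an open subgroup. We omit $\C$ when it is the class of all finite groups. The group $\Comm(\wh\Gamma)$ is defined in the same way from continuous isomorphisms between open subgroups of $\wh\Gamma$. Passing to closures embeds $\Comm_\C(\Gamma)$ in $\Comm(\wh\Gamma)$.
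\end{defn}

Roots are unique in $\Gamma$, so $\Aut(K)$ embeds in $\Comm_\C(\Gamma)$ for every open $K$. The next lemma allows us to regard $\Gamma$ and $\wh\Gamma$ as subgroups of $\Comm(\wh\Gamma)$, acting by conjugation.

\begin{lem}
No non-trivial element of $\wh\Gamma$ centralises an open subgroup.
\end{lem}
\begin{proof}
Otherwise some $g$ centralises $\wh M$, where $M\triangleleft\Gamma$ is open and $g\notin\wh M$. Any $\gamma\in\Gamma\cap g\wh M$ acts trivially on the abelianisation of $\wh M$, hence on $H_1(M;\Z)$. But $\gamma$ gives a fixed-point-free deck transformation of a graph or oriented surface of negative Euler characteristic. This contradicts the Lefschetz fixed point theorem.
\end{proof}

If $g$ is represented by $\phi:K\to K'$, then $g\gamma g^{-1}=\phi(\gamma)$ for $\gamma\in K$. Conversely, if $gKg^{-1}=K'$ for open subgroups $K$ and $K'$, then the resulting isomorphism represents $g$.

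\begin{remk}\label{remk:meets}
A non-trivial subgroup $N<\Comm_\C(\Gamma)$ normalised by $\Gamma$ meets every open subgroup of $\Gamma$ non-trivially. For if $1\neq g\in N$, then there are $\gamma\in\Gamma$ arbitrarily close to $1$ with $g\gamma g^{-1}\gamma^{-1}\neq1$. The same holds for $\wh\Gamma$ in $\Comm(\wh\Gamma)$.
\end{remk}

\subsection{Automorphisms of free groups}

For a free group $K$ of finite rank, $\SAut(K)$ is the group of automorphisms with determinant $1$ on $H_1(K)$. Given a basis, it is generated by the \emph{transvections} $x\mapsto xy^{\pm1}$ and $x\mapsto y^{\pm1}x$, where $x\neq y$ are basis elements and the rest of the basis is fixed \cite{Gersten}. If $K$ has rank at least $3$, then $\SAut(K)$ is perfect, the transvections are all conjugate in it, and it acts transitively on primitive elements.

For a finite group $S$, let $\ell(S)$ be the greatest length of a strictly increasing chain of subgroups, so $\ell(\Z/p)=1$. The following lemma is a weak form of a result of Gilman \cite{Gilman}.

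\begin{lem}(Transitivity)\label{lem:transitive}\\
If $K$ is free of rank $n\geq3\ell(S)$, then $\SAut(K)$ acts transitively on the epimorphisms $K\to S$.
\end{lem}
\begin{proof}
View two epimorphisms as generating $n$-tuples $s$ and $s'$ of $S$. There are sets of positions $I,I'$, each of size at most $\ell(S)$, such that $s|_I$ and $s'|_{I'}$ generate. Choose a set $J$ of $\ell(S)$ positions disjoint from $I\cup I'$. Transvections can change the entries outside a generating set of positions arbitrarily. Starting from $s$, use $I$ to make the entries in $J$ generate. Next use $J$ to make the other entries agree with $s'$, and finally use $I'$ to correct the entries in $J$.
\end{proof}

\subsection{The groups $T$ and $L$}

\begin{defn}\label{defn:TL}
Let $T=T_\C(F)$ be the subgroup of $\Comm_\C(F)$ generated by the groups $\SAut(K)$, for $K<F$ open of rank at least $3$. Let
$$L:=\langle T,\wh F\rangle<\Comm(\wh F).$$
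Every element of $L$ conjugates an open subgroup of $\wh F$ homeomorphically onto another, so $L$ has a unique group topology making it an envelope of $\wh F$.
\end{defn}

\begin{remk}\label{remk:char}
If $M$ is open and characteristic in $K$, and $K$ has rank at least $3$, then $\SAut(K)<\SAut(M)$, because $\SAut(K)$ is perfect. So $T$ is unchanged if we replace $F$ by an open subgroup, and it follows that $T$ is normal in $\Comm_\C(F)$.

Each basis element of $F$ lies in an open subgroup of rank at least $3$, on which it acts as an inner automorphism. Hence $F<T$. Therefore $T$ is dense in $L$, we have $L=T\wh F$, and $L$ too is unchanged on passing to an open subgroup of $F$. We may thus take the rank of $F$ to be as large as we like.
\end{remk}

\section{Rows and columns}\label{sec:grid}

In this section we prove the lemma on which everything else depends. It is convenient to use a version of transvections that does not involve a choice of basis.

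\begin{cons}(Slides)\label{cons:slides}\\
Let $X$ be a finite connected graph with a base vertex. Let $e$ be an oriented edge, and let $w$ be a closed path at the terminal vertex of $e$ which does not traverse $e$ in either direction. The \emph{slide} $E(e,w)$ is the automorphism of the fundamental groupoid of $X$ that sends $e$ to $ew$, and fixes all vertices and all other edges. It is unipotent on $1$-chains, so it defines an element of $\SAut(\pi_1X)$.

Suppose that $y$ is an edge loop at the terminal vertex of $e$, distinct from $e$, and that $w$ avoids both $e$ and $y$. Then $E(y,w)E(e,y)E(y,w)^{-1}=E(e,yw)$. As $w\mapsto E(e,w)$ is a homomorphism, we obtain
\begin{equation}\label{steinberg}
[E(e,y),E(y,w)]=E(e,w).
\end{equation}

Now let $G$ be the deck group of a regular cover $X\to X/G$, and suppose that $w$ avoids all $G$-translates of $e$. Then the slides $E(ge,gw)$, for $g\in G$, commute with each other. Their product
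$$E^G(e,w):=\prod_{g\in G}E(ge,gw)$$
is the lift of a single slide of $X/G$. So on $\pi_1X$ it is the restriction of an element of $\SAut(\pi_1(X/G))$.
\end{cons}

\begin{lem}(Grid Lemma)\label{lem:grid}\\
Let $H$ be a free group of finite rank and let $(\rho_1,\rho_2):H\to S_1\times S_2$ be an epimorphism to a finite group. Suppose that its kernel $M$ contains four elements of some basis of $H$. Then, in $\Comm(H)$,
$$\SAut(M)<D:=\langle\,\SAut(\ker\rho_1),\ \SAut(\ker\rho_2)\,\rangle.$$
\end{lem}
\begin{proof}
Let $X$ be the cover, corresponding to $M$, of the rose on the given basis. Its deck group is $S_1\times S_2$. By Construction \ref{cons:slides}, $D$ contains all elements of the forms $E^{S_1}(e,w)$ and $E^{S_2}(e,w)$. The four basis elements in $M$ lift to four edge loops at each vertex. We call these \emph{petals}, and colour them according to the basis element that they cover.

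First we show that $E(y,z)\in D$ whenever $y$ and $z$ are distinct petals at a vertex $v$. Let $u$ be a third petal at $v$. The factors of $E^{S_1}(y,u)$ involve petals at the vertices of the row $S_1v$, and those of $E^{S_2}(u,z)$ involve petals at the vertices of the column $S_2v$. Factors at different vertices commute, and $S_1v\cap S_2v=\{v\}$. Hence
$$[E^{S_1}(y,u),E^{S_2}(u,z)]=[E(y,u),E(u,z)]=E(y,z).$$

Now choose a maximal tree in $X$, and note that it contains no petals. Every transvection of the associated basis of $M$ is induced by a slide $E(e,w)$, where $e$ is an oriented edge outside the tree and $w$ uses only the tree and one other edge $f$. At most two colours occur among $e$ and $f$. Let $y$ and $z$ be petals of two other colours at the terminal vertex of $e$. Then
\begin{align*}
[E^{S_1}(e,z),E(z,y)]&=E(e,y),\\
[E(y,z),E^{S_1}(z,w)]&=E(y,w).
\end{align*}
Indeed, our choice of colours ensures that in each line the factors indexed by $g\neq1$ commute with all the other slides in that line. They cancel from the commutator, and (\ref{steinberg}) applies. So $E(e,y)$ and $E(y,w)$ lie in $D$. A last application of (\ref{steinberg}) gives $E(e,w)\in D$, and transvections generate $\SAut(M)$.
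\end{proof}

\section{Finitely generated simple groups}\label{sec:discrete}

Theorem \ref{thm:fg} is the combination of Propositions \ref{prop:fg} and \ref{prop:simple} below.

\subsection{Finite generation}

\begin{prop}\label{prop:fg}
Let $\C$ have finite type, let $\ell$ be the maximum of $\ell(S)$ over the simple groups $S\in\C$, and suppose that $F$ has rank at least $3\ell+4$. For each simple $S\in\C$ choose $H_S\triangleleft F$ with $F/H_S\cong S$. Then $T$ is generated by $\SAut(F)$ and the groups $\SAut(H_S)$.
\end{prop}

These are finitely many finitely generated groups, so by Remark \ref{remk:char} it follows that $T$ is finitely generated in every rank. For the class of $p$-groups we have $\ell=1$.

\begin{proof}
Let $D<T$ be the subgroup that they generate. Consider an open subgroup $K$ with a series
$$K=K_d\triangleleft K_{d-1}\triangleleft\cdots\triangleleft K_0=F$$
whose quotients are simple. We show that $\SAut(K)<D$ by induction on $d$. The case $d=0$ is trivial, and the case $d=1$ follows from Lemma \ref{lem:transitive}.

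Let $d\geq2$, and put $H:=K_{d-2}$, $S_1:=H/K_{d-1}$ and $S_2:=K_{d-1}/K$. Let $\rho_1:H\to S_1$ be the quotient map. By Lemma \ref{lem:transitive}, $H$ has a basis in which all but the first $\ell$ elements are killed by $\rho_1$. Define $\rho_2:H\to S_2$ by sending the next $\ell$ basis elements to a generating tuple and killing all the others. Then $(\rho_1,\rho_2)$ is onto, and its kernel $M$ contains at least four basis elements.

Both $\ker\rho_1=K_{d-1}$ and $\ker\rho_2$ have series of length $d-1$. The inductive hypothesis and the Grid Lemma therefore give $\SAut(M)<D$. Now $M$ and $K$ are normal subgroups of $K_{d-1}$ with quotient $S_2$. By Lemma \ref{lem:transitive} they are conjugate under $\SAut(K_{d-1})<D$, so $\SAut(K)<D$. This completes the induction.

Finally, let $K$ be an arbitrary open subgroup. Choose an open characteristic subgroup $M$ of $K$ contained in the normal core of $K$ in $F$. Then $M$ is normal in the core, so it is subnormal in $F$. Hence $\SAut(K)<\SAut(M)<D$ by Remark \ref{remk:char}.
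\end{proof}

\subsection{Simplicity}

Here $\C$ is any full class. For $p$-groups, Proposition \ref{prop:simple} is in \cite{BELRVW}, as is its counterpart for all finite groups, and we likewise begin by finding a primitive element of an open subgroup. We finish with the classical displacement trick (compare \cite{Higman}).

\begin{lem}(Displacement)\label{lem:displace}\\
If $N\triangleleft T$ contains an open subgroup $U$ of $F$, then $N=T$.
\end{lem}
\begin{proof}
Let $K$ be open of rank at least $3$. Shrink $U$ so that it lies in $K$ and has rank at least $4$. Choose an open characteristic subgroup $M$ of $K$ properly contained in $U$, and choose $M<H<U$ with $H/M$ of prime order $p$. There is a basis $a,x_1,x_2,\dots$ of $H$ with all $x_j\in M$. Then $M$ has a basis consisting of $a^p$ and the elements $a^ix_ja^{-i}$ for $0\leq i<p$.

Let $A,B\in\SAut(M)$ be the transvections $x_1\mapsto x_1x_2$ and $x_2\mapsto x_2x_3$ of this basis. The conjugate $aBa^{-1}$ is the transvection $ax_2a^{-1}\mapsto ax_2x_3a^{-1}$, which commutes with $A$. Since $a\in N$, the images of $A$ and $B$ commute in $T/N$. So $N$ contains the transvection $[A,B]$, and hence contains $\SAut(M)$. Thus $\SAut(K)<N$ by Remark \ref{remk:char}.
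\end{proof}

\begin{prop}\label{prop:simple}
Every non-trivial subgroup $N<\Comm_\C(F)$ normalised by $T$ contains $T$. In particular $T$ is simple.
\end{prop}
\begin{proof}
By Remark \ref{remk:meets}, $N\cap F$ is a non-trivial normal subgroup of $F$, so it contains a non-trivial commutator $x$. Such an element is not a proper power \cite{Schutzenberger}, so $\langle x\rangle$ is the centraliser of $x$. It is therefore closed in the pro-$p$ topology, where we choose $p$ with $\Z/p\in\C$.

Ribes and Zalesskii proved that a finitely generated subgroup of $F$ which is closed in the pro-$p$ topology is a free factor of an open subgroup \cite{RZ94}. So $x$ is primitive in an open subgroup $K$. Passing to a normal subgroup of index $p$ that contains $x$, we may assume that $K$ has rank at least $3$. Then $N$ contains every primitive element of $K$, hence contains $K$. Now apply Lemma \ref{lem:displace} to $N\cap T$.
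\end{proof}

\section{Simple envelopes}\label{sec:envelopes}

\subsection{Closed normal subgroups}

A dense simple subgroup does not by itself rule out compact normal subgroups of $L$. We exclude them using Lemma \ref{lem:transitive} again.

\begin{prop}\label{prop:topsimple}
If $\C$ has finite type, then $L$ is topologically simple.
\end{prop}
\begin{proof}
Take $F$ to have rank at least $3\ell+4$, as in Proposition \ref{prop:fg}. Let $N\triangleleft L$ be closed and non-trivial. By Remark \ref{remk:meets}, there are an open $M\triangleleft F$ and an element $r\in N\cap\wh F$ whose image in $F/M$ has prime order $p$. Let $H<F$ be the preimage of the subgroup that it generates. Choose a basis $a,x_1,x_2,\dots$ of $H$ with all $x_j\in M$.

We claim that for each simple $S\in\C$ some continuous epimorphism $\wh M\to S$ is non-trivial on $N\cap\wh M$. Define an epimorphism
$$\pi:\wh H\longrightarrow S^p\rtimes\Z/p$$
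to the wreath product by sending $a$ to a generator of $\Z/p$, and the $x_j$ to generators of the first copy of $S$. Then $\pi^{-1}(S^p)=\wh M$. The normal subgroup $\pi(N\cap\wh H)$ contains $\pi(r)$, which conjugates the first copy of $S$ to a different copy. For $s$ in the first copy, $[\pi(r),s]$ therefore lies in $\pi(N\cap\wh M)$ and has first coordinate $s^{-1}$. So the first coordinate of $\pi|_{\wh M}$ is the required epimorphism.

The group $N\cap\wh M$ is invariant under $\SAut(M)$. By the claim and Lemma \ref{lem:transitive}, it is not killed by any continuous epimorphism from $\wh M$ to a finite simple group. Every proper closed normal subgroup of $\wh M$ is killed by such an epimorphism, so $\wh M<N$. Lemma \ref{lem:displace} gives $T<N$, and $T$ is dense in $L$.
\end{proof}

\subsection{Dense normal subgroups}

For an element $t$ of a topological group, write $\con(t)$ for the subgroup of those $x$ with $t^kxt^{-k}\to1$ as $k\to\infty$. We need two known theorems.

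\begin{thm}(Caprace--Reid--Willis \cite{CRW14})\label{thm:CRW}\\
A dense normal subgroup of a totally disconnected locally compact group contains the closure of $\con(t)$ for every element $t$ of the group.
\end{thm}

\begin{thm}(Nikolov--Segal \cite{NS})\label{thm:NS}\\
If a profinite group $U$ is topologically generated by $x_1,\dots,x_n$, then every element of the closure of $[U,U]$ is a finite product of commutators of the $x_i^{\pm1}$ with elements of $U$.
\end{thm}

\begin{prop}\label{prop:abssimple}
If $\C$ has finite type, then $L$ is abstractly simple.
\end{prop}
\begin{proof}
Let $x_1,\dots,x_n$ be a basis of $F$, with $n\geq3$, and let $m$ be the product of the primes $p$ with $\Z/p\in\C$. Fix $i\neq j$, and let $K$ be the kernel of the map $F\to\Z/m$ that sends $x_i$ to $1$ and the other basis elements to $0$. Both $x_i$ and $x_j$ are primitive in $F$, and both $x_j$ and $x_i^m$ are primitive in $K$. So there is $t\in T$ with $tx_it^{-1}=x_i^m$. By the choice of $m$ we have $x_i^{m^k}\to1$ in $\wh F$, so $x_i\in\con(t)$.

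A non-trivial normal subgroup $N\triangleleft L$ is dense by Proposition \ref{prop:topsimple}. By Theorem \ref{thm:CRW} it contains the closure of each $\langle x_i\rangle$. By Theorem \ref{thm:NS} it also contains the closure of $[\wh F,\wh F]$. The product of these subgroups is $\wh F$. So $N$ is open and dense, and hence $N=L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:envelope}}

\begin{proof}[Proof of Theorem \ref{thm:envelope}]
Suppose that $\C$ has finite type. By Theorem \ref{thm:fg}, $L$ is generated by $\wh F$ and a finite set. It is abstractly simple by Proposition \ref{prop:abssimple}. So (1) implies (2), and clearly (2) implies (3).

That (3) implies (1) is known (see \cite{CRW17}), and we recall the argument. A compactly generated envelope acts transitively on a connected graph of finite valence $d$, with $\wh F$ as the stabiliser of a vertex $v$ \cite{KM}. The kernel is a compact normal subgroup. An infinite profinite group is not topologically simple, so the kernel is proper, and hence trivial. The pointwise stabilisers of the balls about $v$ thus form a base of open normal subgroups of $\wh F$, and their successive quotients embed in powers of $\operatorname{Sym}(d)$. So all composition factors of finite continuous quotients of $\wh F$ have order at most $d!$. Every simple group in $\C$ is such a factor, since $F$ has open normal subgroups of arbitrarily large rank.
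\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
By Theorem \ref{thm:fg}, a common closed characteristic subgroup is normalised by $T$. It is also normalised by $\wh F$. It is therefore a compact normal subgroup of $L$, so it is trivial.
\end{proof}

\section{Normal subgroups of commensurators}\label{sec:normal}

In this section $\C$ is any full class. We first package the composition factor obstruction as a homomorphism, and then identify its kernel.

\begin{cons}(Counting composition factors)\label{cons:delta}\\
For $G\in\C$, let $\cf(G)\in Z(\C)$ be the sum of its non-abelian composition factors, counted with multiplicity. For open subgroups $K<H$ of $F$ put
$$c(H,K):=\cf(H/M)-\cf(K/M),$$
where $M<K$ is open and normal in $H$. By the Jordan--H\"older theorem, shrinking $M$ changes both terms by the same amount, so $c(H,K)$ is well defined. It is invariant under isomorphisms of pairs, and it is additive along chains of subgroups. For $g\in\Comm_\C(F)$ represented by an isomorphism $K\to K'$, set
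$$\delta(g):=c(F,K')-c(F,K).$$
By the two properties of $c$, this does not depend on the representative and defines a homomorphism $\delta:\Comm_\C(F)\to Z(\C)$.

It is onto. For a non-abelian simple $S\in\C$, take an open subgroup of large rank, and let $K$ and $K'$ be normal subgroups of it with quotients $\Z/|S|$ and $S$. These have equal index, so they are isomorphic, and $\delta$ sends any isomorphism $K\to K'$ to $S$.
\end{cons}

\begin{lem}\label{lem:series}
Let $F_0<F$ be open. Suppose that open subgroups $K,K'$ have subnormal series in $F_0$ with the same simple quotients $S_1,\dots,S_d$, up to order. If $F_0$ has rank at least $3\ell(S_i)$ for all $i$, then $K$ and $K'$ are conjugate under $T$.
\end{lem}
\begin{proof}
Suppose first that the quotients occur in the same order. If an element of $T$ conjugates the $i$th term of one series to the $i$th term of the other, then Lemma \ref{lem:transitive} lets us adjust it to match the next terms. So the conjugacy class of the last term depends only on the sequence of quotients. A series that passes through the kernel of an epimorphism to $S_i\times S_{i+1}$ can list these two quotients in either order. Hence the conjugacy class does not depend on the order either.
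\end{proof}

\begin{lem}\label{lem:kernel}
The kernel of $\delta$ is generated by the groups $\Aut(K)$, for $K<F$ open.
\end{lem}
\begin{proof}
Clearly these groups lie in the kernel. Let $\delta(g)=0$. By Remark \ref{remk:subclass} we have $g\in\Comm_{\C_0}(F)$ for some $\C_0\subset\C$ of finite type. All subgroups in this proof will be $\C_0$-open. Choose $F_0<F$ of rank at least $3\ell(S)$ for all simple $S\in\C_0$.

Take $M\triangleleft F_0$ such that $gMg^{-1}<F_0$, and then take $K'\triangleleft F_0$ inside $gMg^{-1}$. The group $K:=g^{-1}K'g$ is normal in $M$, so $K$ and $K'$ are both subnormal in $F_0$. Choose series for them with simple quotients. The non-abelian quotients agree up to order because $\delta(g)=0$. The abelian ones then agree as well, because isomorphic subgroups of $F_0$ have equal index. By Lemma \ref{lem:series} there is $t\in T$ with $tKt^{-1}=K'$, and then $t^{-1}g\in\Aut(K)$.
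\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
By Proposition \ref{prop:simple} and Construction \ref{cons:delta}, it remains to bound $\ker\delta/T$. By Lemma \ref{lem:kernel} this group is generated by the images $Q_K$ of the groups $\Aut(K)$. We have $|Q_K|\leq2$ when $K$ has rank at least $3$.

If $M$ is open and characteristic in $K$, then $Q_K<Q_M$. The same holds if $K/M$ is a simple group in $\C$ and $K$ has rank at least $3\ell(K/M)$. Indeed, by Lemma \ref{lem:transitive} some element of a basis of $K$ lies in $M$, and inverting it gives an automorphism of determinant $-1$ that preserves $M$.

Now let $K$ and $K'$ be open, and work with a subclass of finite type as in Remark \ref{remk:subclass}. Pass to characteristic subgroups of $K$ and $K'$ of large rank, and then descend by simple quotients to a common normal subgroup $M$. We get $Q_K,Q_{K'}<Q_M$. So $\ker\delta/T$ is a directed union of groups of order at most $2$.

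Finally, suppose that $\Z/2\in\C$. Let $K$ have basis $a,x_1,x_2,\dots$, of size at least $3$, and let $M$ be the subgroup of index $2$ containing all $x_j$. The automorphism inverting $a$ and $x_1$ lies in $\SAut(K)$. On $H_1(M)$ it negates the classes of $a^2$, $x_1$ and $ax_1a^{-1}$, and it fixes the other basis classes. So $T$ contains an automorphism of $M$ of determinant $-1$, and $Q_K<Q_M=\{1\}$.
\end{proof}

\section{Surface groups}\label{sec:surfaces}

Now let $\Gamma$ be a closed orientable surface group of genus at least $2$. For an open subgroup $K$, write $\Sigma_K$ for the corresponding cover and $\Aut^+(K)$ for the group of orientation-preserving automorphisms. In this section $T$ denotes the subgroup of $\Comm_\C(\Gamma)$ generated by all the groups $\Aut^+(K)$, and $L:=\langle T,\wh\Gamma\rangle$. As in Remark \ref{remk:char}, $T$ contains $\Gamma$ and is normal in $\Comm_\C(\Gamma)$, we have $L=T\wh\Gamma$, and both groups are unchanged on passing to an open subgroup.

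We use the following standard facts, all of which can be found in \cite{FM}.
\begin{enumerate}[label=(S\arabic*)]
\item $\Aut^+(K)$ is the mapping class group of $\Sigma_K$ with a marked point, and $\Aut^+(K)/K=\Mod(\Sigma_K)$. It is generated by finitely many Dehn twists.
\item\label{S:twists} For a compact connected oriented surface $R$ of genus at least $2$, $\Mod(R)$ is generated by the twists about non-separating curves, and these are all conjugate. It is perfect if the genus is at least $3$.
\item\label{S:transitive} $\Aut^+(K)$ acts on $H_1(K)$ as the full integral symplectic group, so it is transitive on the epimorphisms from $K$ to a given finite cyclic group. It is also transitive on the elements of $K$ represented by non-separating simple curves.
\item\label{S:Lickorish} (Lickorish) Let $(\alpha_i,\beta_i)$ be a geometric symplectic basis of a closed surface. Join each $\alpha_i$ to $\alpha_{i+1}$ by an arc. Suppose that the arcs are disjoint, that they meet the basis curves only at their endpoints, and that two arcs ending on the same $\alpha_i$ arrive from opposite sides. Let $\gamma_i$ be the band sum of $\alpha_i$ and $\alpha_{i+1}$ along their arc. Then the twists about the curves $\alpha_i,\beta_i,\gamma_i$ generate the mapping class group.
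\end{enumerate}

\subsection{Rows and columns on a surface}

\begin{lem}(Surface Grid Lemma)\label{lem:sgrid}\\
Let $H$ be a closed orientable surface group of genus at least $4$. There is an epimorphism $(\rho_1,\rho_2):H\to\Z/p\times\Z/p$ whose kernel $M$ satisfies
$$\Aut^+(M)<\langle\,\Aut^+(\ker\rho_1),\ \Aut^+(\ker\rho_2)\,\rangle.$$
\end{lem}
\begin{proof}
Form $\Sigma_H$ from $\R^2/\Z^2$ by replacing a disc in the middle of the unit square with a one-holed surface $R$ of genus at least $3$. Let $\rho_1,\rho_2$ be the two coordinates modulo $p$. Then $\Sigma_M$ is obtained from $\R^2/p\Z^2$ by inserting a copy of $R$ into each unit square. A \emph{row} of $\Sigma_M$ is the union of the $p$ squares at a given height, together with their copies of $R$. \emph{Columns} are defined similarly.

The group on the right of the displayed inclusion contains $M$. Let $D<\Mod(\Sigma_M)$ be the image of its intersection with $\Aut^+(M)$. We must show that $D=\Mod(\Sigma_M)$. A homeomorphism of one row, fixing its boundary, can be performed simultaneously in all rows. The result commutes with vertical translations, so it descends to one of the two intermediate covers, and it lies in $D$. The same goes for columns.

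In particular, given $f,f'\in\Mod(R)$, we can perform $f$ in every square of one column and $f'$ in every square of one row. The commutator is $[f,f']$, performed in a single square. By \ref{S:twists}, $D$ contains every twist supported in a single copy of $R$. Conjugating by the simultaneous homeomorphisms, we obtain the twists about all non-separating curves of any one row. By \ref{S:twists} again, $D$ contains every mapping class supported in one row, and similarly in one column.

It remains to find a system as in \ref{S:Lickorish} in which each curve lies in a row or a column. Let $\alpha_0$ and $\beta_0$ be the images of the horizontal and vertical axes. Order the squares by starting at $[0,1]^2$, going right along the bottom row, then left along the next row, and so on. Extend $(\alpha_0,\beta_0)$ to a geometric symplectic basis by taking bases of the copies of $R$ in this order. The arc from $\alpha_0$ to $\alpha_1$ can be drawn in the first square. Every later arc can be drawn in one square or in the union of two consecutive squares. This gives the required system.
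\end{proof}

\begin{lem}(Surface displacement)\label{lem:sdisplace}\\
Suppose that $N\triangleleft T$ contains a non-trivial element of an open subgroup $U$ that is represented by a simple curve on $\Sigma_U$. Then $N=T$.
\end{lem}
\begin{proof}
If the curve separates, then it lifts to a non-separating curve in a $\Z/p$-cover that is connected over both sides, where $\Z/p\in\C$. So we may assume that it does not separate. Then $U<N$ by \ref{S:transitive}.

Let $K$ be open. As in Lemma \ref{lem:displace}, choose an open characteristic subgroup $M$ of $K$ and a subgroup $M<H<U\cap K$ of genus at least $4$, with $H/M$ of prime order. Then $N\cap\Aut^+(M)$ is the preimage of a normal subgroup of $\Mod(\Sigma_M)$ that contains the deck group $H/M$. By \ref{S:transitive}, some one-holed subsurface of $\Sigma_H$ of genus $3$ lifts to a subsurface $R\subset\Sigma_M$ disjoint from its translates. Any two mapping classes supported in $R$ therefore commute modulo $N$. By \ref{S:twists}, $N$ contains a non-separating twist, and so $\Aut^+(K)<\Aut^+(M)<N$.
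\end{proof}

\subsection{Proof of Theorem \ref{thm:surface}}

\begin{proof}[Proof of part (1)]
Let $\C$ be the class of $p$-groups. We may assume that $\Gamma$ has genus at least $4$. Run the induction of Proposition \ref{prop:fg}, with \ref{S:transitive} in place of Lemma \ref{lem:transitive} and Lemma \ref{lem:sgrid} in place of Lemma \ref{lem:grid}. Note that \ref{S:transitive} lets us prescribe $\rho_1$ in Lemma \ref{lem:sgrid}. We find that $T$ is generated by $\Aut^+(\Gamma)$ and $\Aut^+(H)$ for one normal subgroup $H$ of index $p$. Hence $L$ is compactly generated.

Let $N\triangleleft L$ be non-trivial, and pick $1\neq g\in N\cap\wh\Gamma$ by Remark \ref{remk:meets}. Let $W\triangleleft\wh\Gamma$ be open with $g\notin W$, and write $\langle g\rangle W=\wh K$. Then $g$ is non-zero in the Frattini quotient $H_1(K;\Z/p)$ of $\wh K$. By \ref{S:transitive}, $N\cap\wh K$ maps onto this quotient, so it contains a topological generating set $g_1,\dots,g_n$ of $\wh K$. In a pro-$p$ group with such generators, every element of the closed commutator subgroup is a product of commutators with $g_1,\dots,g_n$ \cite[proof of Proposition 1.19]{DDMS}. So $N$ contains the closure of $[\wh K,\wh K]$. In particular it contains an essential separating curve of $\Sigma_K$, and $T<N$ by Lemma \ref{lem:sdisplace}.

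Since $L=T\wh K$, the group $L/N$ is a quotient of $H_1(K;\Z_p)$ on which $\Aut^+(K)$ acts trivially. But the elements $\tau v-v$, for $\tau$ an integral symplectic transvection and $v\in H_1(K;\Z_p)$, generate $H_1(K;\Z_p)$ as an abstract group. Thus $N=L$.
\end{proof}

For part (2) we need a substitute for Lemma \ref{lem:transitive}. Call a normal subgroup $M\triangleleft K$ \emph{null} if the map $H_2(K;\Z)\to H_2(K/M;\Z)$ is zero. This is automatic if $K/M$ is cyclic.

\begin{thm}(Dunfield--Thurston \cite{DT})\label{thm:DT}\\
Let $S$ be a non-abelian finite simple group. If $K$ is a closed orientable surface group of sufficiently large genus, then $\Aut^+(K)$ acts transitively on the null normal subgroups of $K$ with quotient $S$.
\end{thm}

\begin{proof}[Proof of part (2)]
Let $\C$ be the class of all finite groups. A non-trivial subgroup of $\Comm(\Gamma)$ normalised by $T$ contains a non-trivial element of $\Gamma$, by Remark \ref{remk:meets}. By Scott's theorem \cite{Scott}, this element is represented by a simple curve in a finite cover. So the subgroup contains $T$ by Lemma \ref{lem:sdisplace}, which proves the first assertion.

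Construction \ref{cons:delta} applies to $\Gamma$ without change. Together with the orientation character it gives an epimorphism $\Comm(\Gamma)\to\Z/2\times Z(\C)$ that kills $T$. Let $g$ lie in its kernel. As in Lemma \ref{lem:kernel}, represent $g$ by an isomorphism $K\to K'$ between subnormal subgroups of a finite-index subgroup $\Gamma_0$, such that all the simple quotients in their series lie in a class $\C_0$ of finite type. The genus of $\Gamma_0$ is chosen after $\C_0$, so we may take it large enough for Theorem \ref{thm:DT} and at least $2\ell(S)$, for all simple $S\in\C_0$.

We first arrange that every step of both series is null. Let $K_i$ be the terms of the series for $K$, and let $e\geq1$ annihilate $H_2(S;\Z)$ for all simple $S\in\C_0$. Choose an epimorphism $\chi:\Gamma_0\to\Z$, write $\chi(K)=k\Z$, and put $\Lambda:=\chi^{-1}(ek\Z)$. Each $K_i\cap\Lambda$ is normal in $K_i$, of index divisible by $e$. So its image in the simple group $K_i/K_{i+1}$ is either trivial or everything, and its fundamental class maps to zero. After refining the cyclic step $\Lambda\triangleleft\Gamma_0$, we get a series for $K\cap\Lambda$ in which every step is null, with quotient either in $\C_0$ or of prime order. Moreover $K/(K\cap\Lambda)\cong\Z/e$. Construct $K'\cap\Lambda'$ in the same way. By \ref{S:transitive}, after composing $g$ with an element of $\Aut^+(K')$ we may assume that it takes $K\cap\Lambda$ to $K'\cap\Lambda'$.

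As in Lemma \ref{l:kernelref}, the two new series have the same quotients up to order. The proof of Lemma \ref{lem:series} now applies to series with null steps, using Theorem \ref{thm:DT} and \ref{S:transitive}. To interchange two consecutive quotients, we use an epimorphism to their product that factors through a free group. This exists by our choice of genus, and it makes both steps null in either order. So the last terms of the two series are conjugate under $T$. Hence $g$ is the product of an element of $T$ and an element of $\Aut^+(K\cap\Lambda)$, and $g\in T$.
\end{proof}

\makeatletter
\protected@edef\@currentlabel{6.3}\label{l:kernelref}
\makeatother

\end{document}
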